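# The critical logarithm for almost everywhere convergence of rectangular Fourier sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d$ be even. We prove that the rectangular Fourier sums of $f\in C(\mathbb T^d)$ converge almost everywhere if $f$ has modulus of continuity $o(\log^{-d/2}(1/\delta))$. Here $o$ cannot be replaced by $O$. For $d=2$ this removes the triple logarithm from Oskolkov's theorem of 1974. We also show that, for every $d\ge2$ and $1<p<\infty$, the critical power of the logarithm for the $L^p$ modulus of continuity is $\lfloor d/2\rfloor$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $d\ge2$ and $k=\lfloor d/2\rfloor$. The rectangular Fourier sums of $f\in L^1(\mathbb T^d)$ are
$$S_{\mathbf m}f(x)=\sum_{|\nu_1|\le m_1,\dots,|\nu_d|\le m_d}\hat f(\nu)e^{i\nu\cdot x}.$$
Convergence is meant in Pringsheim's sense, that is, as $\min_a m_a\to\infty$. We write $\omega(f,\delta)_p$ for the $L^p$ modulus of continuity, and put $\ell_1=\log(1/\delta)$, $\ell_2=\log\ell_1$, $\ell_3=\log\ell_2$.

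### Previous results

Fefferman [F1] showed that continuity does not imply almost everywhere convergence. Bakhbukh and Nikishin [BN] obtained divergence on a set of positive measure with $d=2$ and $\omega(f,\delta)_\infty=O(\ell_1^{-1})$. Bakhvalov [B] did so for every even $d$, with $O(\ell_1^{-d/2})$.

Oskolkov [O] proved that, for $d=2$, the condition $\omega(f,\delta)_\infty=o(\ell_1^{-1}\ell_3^{-1})$ implies convergence almost everywhere. Goginava [G3] recently extended this to sectional BMO moduli, but for regularly decaying moduli his criterion retains the factor $\ell_3$. The sharp Oskolkov problem for $d>2$ is recorded as open in [G1].

The best sufficient conditions in $L^p$ that I know of are the following.

* Kaczmarz [Ka] and Kojima [Ko]: $\sum|\hat f(\nu)|^2\prod_a\log(|\nu_a|+2)<\infty$. Consequently $\omega(f,\delta)_2=O(\ell_1^{-d/2}\ell_2^{-1/2-\varepsilon})$ suffices [G2].
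* Goginava [G1], extending work of Zhizhiashvili: for $1\le p\le2$, a Dini-type condition that includes $\omega(f,\delta)_p=O(\ell_1^{-d/p}\ell_2^{-1-\varepsilon})$.
* Masyutin [M]: for $d=2$ and $1<p<\infty$, a Dini-type condition that includes $\omega(f,\delta)_p=O(\ell_1^{-1}\ell_2^{-1/p-\varepsilon})$.

### New results

**Theorem 1.** *Let $d$ be even and $f\in C(\mathbb T^d)$. If $\omega(f,\delta)_\infty=o(\ell_1^{-d/2})$, then $S_{\mathbf m}f\to f$ almost everywhere.*

This matches the examples of [BN] and [B], and so settles Oskolkov's problem in every even dimension.

**Theorem 2.** *Let $d\ge2$, $1<p<\infty$ and $f\in L^p(\mathbb T^d)$. Then $S_{\mathbf m}f\to f$ almost everywhere provided that*
$$\sum_{j\ge3}\frac{\big[\omega(f,1/j)_p\,(\log j)^k(\log\log j)^d\big]^p}{j\log j}<\infty .$$
*The same conclusion holds if $\sum_{|\nu|\ge3}|\hat f(\nu)|^2(\log|\nu|)^{2k}(\log\log|\nu|)^{2d}<\infty$. The exponents $k$ and $2k$ cannot be lowered.*

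Theorem 2 improves the known power of the logarithm whenever $d\ge3$ and either $d$ is odd or $p<2$. For example, $(\log|\nu|)^{2+\varepsilon}$ is a Weyl multiplier for triple series, in place of $(\log|\nu|)^3$. Goginava [G1] asks whether $\omega(f,\delta)_p=o(\ell_1^{-d/p}\ell_3^{-1})$ suffices. Theorem 2 shows that it does for $1<p<2$, and for $p=2$ with $d$ odd.

Both theorems come from maximal inequalities. For positive integers $n_1,\dots,n_d$ put
$$S^*_{\mathbf n}f=\max_{m_a\le 2^{n_a}}|S_{\mathbf m}f|,\qquad n=\max(2,n_1,\dots,n_d),\qquad
\kappa=\begin{cases}n^{k-1}\min_a n_a,&d=2k,\\ n^k,&d=2k+1.\end{cases}$$

**Theorem 3.** *(a) For $1<p<\infty$ we have $\|S_{\mathbf n}^*f\|_p\le C_{d,p}\,\kappa\,(\log n)^d\|f\|_p$.*

*(b) If $d=2k$ and $\|f\|_\infty\le1$, then*
$$\int_{\mathbb T^d}\big(S^*_{\mathbf n}f-C_d\sqrt{n_1\cdots n_d}\big)_+\le C_d\,n^{k-1/4}.$$

In odd dimensions the condition $o(\ell_1^{-k})$ is not sufficient.

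**Theorem 4.** *For odd $d\ge3$ there is $f\in C(\mathbb T^d)$ with $\omega(f,\delta)_\infty=O(\ell_1^{-k}\ell_3^{-1})$ whose rectangular sums diverge on a set of positive measure.*

I do not determine the optimal iterated logarithm in Theorem 2. In particular, for continuous functions in odd dimensions a gap remains between $\ell_1^{-k}\ell_3^{-1}$ and $\ell_1^{-k}\ell_2^{-d-\varepsilon}$.

### Method

We follow the scheme of Masyutin [M], which has its roots in [O]. One works with blocks of degree $2^{2^t}$, proves a maximal inequality for each block by passing to one-dimensional sections, and adds the $p$-th powers of the block estimates.

In [M] the sections are handled by the Carleson–Hunt theorem, which saves one logarithm. We instead take sections, in all directions, of the level sets of the maximizing frequency. The Loomis–Whitney inequality then shows that the scales contributing at a typical point are described by monotone conditions on *pairs* of coordinates. Such a set has only $O(n^k)$ corners. For Theorem 3(b) we add a concentration estimate of the kind used in last-passage percolation.

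Constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $d$ and $p$ unless indicated otherwise. In Sections 2–5 we also allow $d=1$.

## 2. A model operator

Fix a smooth even function $\chi$ with $1_{[-1/2,1/2]}\le\chi\le1_{[-1,1]}$. For an interval $J=\{u,\dots,v\}$ of positive integers put
$$\psi_j(t)=\frac{\chi(2^jt)-\chi(2^{j+1}t)}{t},\qquad \psi_J(t)=\sum_{j\in J}\psi_j(t)=\frac{\chi(2^ut)-\chi(2^{v+1}t)}t .$$
These are Calderón–Zygmund kernels uniformly in $J$: we have $|\hat\psi_J|\lesssim1$, $|\psi_J(t)|\lesssim|t|^{-1}$ and $|\psi_J'(t)|\lesssim t^{-2}$.

A *box* is a product $B=J_1\times\dots\times J_d$ of integer intervals. Its least and greatest elements are $B^-$ and $B^+$, and its cardinality is $\#B$. For $x,\xi\in\mathbb R^d$ define
$$T_B^\xi f(x)=\int_{\mathbb R^d} f(x-t)e^{i\xi\cdot t}\prod_a\psi_{J_a}(t_a)\,dt,\qquad T_B^*f=\sup_\xi|T^\xi_Bf|.$$
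We write $T^\xi_{\mathbf j}$ when $B=\{\mathbf j\}$. By continuity in $\xi$, the supremum can be approached by Borel choices $\xi(x)$.

A dyadic rectangle $R\subset\mathbb R^d$ has *scale* $\mathbf j$ if its sides have lengths $2^{-j_a}$. Let $\mathbb E_{\mathbf j}$ denote averaging over these rectangles. Let $\mathbb E_l^b$ denote averaging over dyadic intervals of length $2^{-l}$ in the variable $x_b$ alone. On a rectangle $R$ of scale $B^-$, the function $T_B^\xi f$ depends only on $f1_{3R}$.

We shall twice use the following observation. Suppose that $K_a$ is a sum of at most two functions $\alpha e^{i\theta t}\psi_{J_a}(t)$ with $|\alpha|\le1$, plus an error bounded by $\rho_a(t)$. Expanding the tensor product gives
$$|f*(K_1\otimes\dots\otimes K_d)|\le2^d\sum_{A\subset\{1,\dots,d\}}\rho_{A^c}*T^*_{B_A}f. \tag{1}$$
Here $B_A=\prod_{a\in A}J_a$, the operator $T^*_{B_A}$ acts in the variables indexed by $A$, and $\rho_{A^c}=\bigotimes_{a\notin A}\rho_a$ acts by convolution in the others.

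For $m\le2^{n_a}$ and $|t|\le\pi$, the Dirichlet kernel satisfies
$$\Big|\frac{\sin(m+\frac12)t}{\sin(t/2)}-2\sin\big((m+\tfrac12)t\big)\,\psi_{\{1,\dots,n_a\}}(t)\Big|\lesssim1+2^{n_a}1_{|t|\le2^{-n_a}}.$$
Hence $S^*_{\mathbf n}f$ is bounded by the right side of (1), with $\|\rho_a\|_1\lesssim1$ and with $B$ equal to
$$Q=\prod_a\{1,\dots,n_a\}.$$

The next lemma is the classical Kolmogorov–Seliverstov–Plessner argument.

**Lemma 5.** $\|T_B^*f\|_2\lesssim(\#B)^{1/2}\|f\|_2$.

*Proof.* Let $Tf(x)=T_B^{\xi(x)}f(x)$. The kernel of $T$ composed with its adjoint has modulus
$$\prod_a\Big|\int\psi_{J_a}(x_a-z)\psi_{J_a}(y_a-z)e^{i(\xi_a(y)-\xi_a(x))z}\,dz\Big|.$$
Expand each factor and group the terms by the smaller of the two indices, say $j$. The group vanishes unless $|x_a-y_a|\le2^{1-j}$. By Plancherel's theorem it is at most $C\|\hat\psi_j\|_1\sup_J\|\hat\psi_J\|_\infty\lesssim2^j$. Schur's test now bounds the composition by $C\,\#B$. ∎

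## 3. Staircases

An *up-set* in $\mathbb Z^2$ is a set closed under increasing either coordinate. A *staircase* is a set of the form
$$U=\{\mathbf j\in B:\ (j_a,j_b)\in U_{ab}\text{ for all }a\ne b\},$$
where $B$ is a possibly empty box, each $U_{ab}$ is an up-set, and $U_{ba}$ is the transpose of $U_{ab}$. The intersection of a staircase with a box is a staircase.

For finitely supported $u:\mathbb Z^d\to\mathbb R$ put
$$\partial u(\mathbf c)=\sum_{\epsilon\in\{0,1\}^d}(-1)^{|\epsilon|}u(\mathbf c-\epsilon),\qquad\text{so that}\qquad u(\mathbf j)=\sum_{\mathbf c\le\mathbf j}\partial u(\mathbf c). \tag{2}$$
A *corner* of $U$ is a point where $\partial1_U\neq0$.

Let $\tau_{ab}(l)=\inf\{j:(j,l)\in U_{ab}\}$. If $\pi$ is a partition of $\{1,\dots,d\}$ into pairs (a *matching*), we say that a corner $\mathbf c$ has *type* $\pi$ if
$$c_a\in\{\tau_{ab}(c_b),\ \tau_{ab}(c_b-1)\} \tag{3}$$
for both orderings of every pair $\{a,b\}\in\pi$.

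**Lemma 6.** *Let $U$ be a staircase. A box with sides of at most $h$ elements contains $O(h^k)$ corners of $U$. If $d=2k$, then:*

1. *$O(h^{k-1})$ of these corners have a prescribed value of a given coordinate;*
2. *all but $O(h^{k-1})$ of them have type $\pi$ for some matching $\pi$.*

*In particular, a staircase contained in $Q$ has $O(\kappa)$ corners.*

*Proof.* Let $\mathbf c$ be a corner and fix $a$. For some $\epsilon$ with $\epsilon_a=0$, exactly one of $\mathbf c-\epsilon$ and $\mathbf c-\epsilon-e_a$ lies in $U$. So one of the conditions defining $U$ distinguishes these two points. If it is the box condition, then $c_a$ takes one of two fixed values. Otherwise (3) holds for some $b\ne a$. In that case choose one such $b$ and draw an arrow $a\to b$.

There are $O(1)$ possible arrow diagrams. The cycles of a diagram are disjoint and have length at least two, so there are at most $k$ of them. Once one coordinate on each cycle is prescribed, (3) leaves at most $2^d$ possibilities for $\mathbf c$. This gives the bound $O(h^k)$.

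If $d=2k$, a diagram with $k$ cycles is a matching, which proves statement 2. For a matching, any given coordinate can be one of those prescribed, which proves statement 1.

Finally, the corners of a staircase in $Q$ satisfy $1\le c_a\le n_a+1$. For even $d$, apply statement 1 to a coordinate with the least $n_a$. ∎

Now let $E\subset\mathbb R^d$ be a Borel set of finite measure and let $\xi:E\to\mathbb R^d$ be Borel. Let $\mathcal P_{a,j}$ be the partition of $E$ according to the value of $\lfloor2^{-j}\xi_a\rfloor$. Let $\mathcal P_{\mathbf j}$ be the common refinement of $\mathcal P_{1,j_1},\dots,\mathcal P_{d,j_d}$.

For a countable partition $\mathcal P$ of $E$ and an averaging operator $\mathbb E$, put
$$D(\mathcal P,\mathbb E)(x)=\mathbb E1_P(x)\qquad(x\in P\in\mathcal P).$$
The quantity $D_{\mathbf j}=D(\mathcal P_{\mathbf j},\mathbb E_{\mathbf j})$ is a multiparameter version of the density of a tile in [F2].

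**Lemma 7.** *Let $0<\sigma<1$. There is $E'\subset E$ with $|E\setminus E'|\lesssim n^{d+1}\sigma|E|$ such that for each $x\in E'$ there is a staircase $U(x)\subset Q$, closed upwards in $Q$, with*
$$D_{\mathbf j}(x)<\sigma\quad\text{for }\mathbf j\in Q\setminus U(x),\qquad D_{\mathbf j}(x)\ge\sigma^{5d^2}\quad\text{for }\mathbf j\in U(x).$$

*Proof.* For fixed values of the parameters, each of the following statements holds on $E$ outside a set of measure at most $\sigma|E|$.

(a) *If $\mathbb E'$ is conditional expectation on a finer $\sigma$-algebra than $\mathbb E$, then $D(\mathcal P,\mathbb E')\ge\sigma D(\mathcal P,\mathbb E)$.*

Indeed, let $G=\{\mathbb E'1_P<\sigma\mathbb E1_P\}$. Then $|P\cap G|=\int_G\mathbb E'1_P\le\sigma|P|$. Now sum over $P\in\mathcal P$.

(b) *If $D(\mathcal P,\mathbb E^b_{j_b})\ge\eta$ for every $b$, then $D(\mathcal P,\mathbb E_{\mathbf j})\ge\sigma^{d-1}\eta^d$.*

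This is trivial for $d=1$. For $d\ge2$, let $R$ have scale $\mathbf j$ and let $P\in\mathcal P$ have density $\rho<\sigma^{d-1}\eta^d$ in $R$. The set $G_b=R\cap\{\mathbb E^b_{j_b}1_P\ge\eta\}$ is a cylinder in direction $b$, of relative measure at most $\rho/\eta$. The Loomis–Whitney inequality [LW] bounds the relative measure of the intersection of such cylinders by the product of their relative measures raised to the power $1/(d-1)$. Thus
$$|G_1\cap\dots\cap G_d|\le(\rho/\eta)^{d/(d-1)}|R|\le\sigma|P\cap R|.$$
Now sum over $P$ and $R$.

(c) *If $D(\mathcal P_{a,j_a},\mathbb E_{\mathbf j})\ge\eta$ for every $a$, then $D_{\mathbf j}\ge\sigma\eta^d$.*

Let $\rho=|E\cap R|/|R|$. Each $\mathcal P_{a,j_a}$ has at most $\rho/\eta$ members of density at least $\eta$ in $R$. These form at most $\rho\eta^{-d}$ intersections. The intersections of density below $\sigma\eta^d$ therefore occupy measure at most $\sigma|E\cap R|$ in $R$. This proves (c).

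For all $a,b$, including $a=b$, define
$$H_{ab}(x)=\big\{(j,l)\in\mathbb Z^2:\ D(\mathcal P_{a,j},\mathbb E^b_{l'})(x)\ge\sigma^2\text{ for some }1\le l'\le l\big\}.$$
This is an up-set, because $\mathcal P_{a,j}$ becomes coarser as $j$ grows. Let $U(x)$ consist of those $\mathbf j\in Q$ with $(j_a,j_b)\in H_{ab}(x)$ for all $a,b$. The conditions with $a=b$ are lower bounds on single coordinates. So $U(x)$ is a staircase, closed upwards in $Q$.

Remove from $E$ the exceptional sets of the $O(n^{d+1})$ applications of (a)–(c) made in the next two paragraphs.

Suppose that $\mathbf j\in Q$ and $D_{\mathbf j}(x)\ge\sigma$. Then $D(\mathcal P_{a,j_a},\mathbb E_{\mathbf j})(x)\ge\sigma$ for all $a$. By (a), $D(\mathcal P_{a,j_a},\mathbb E^b_{j_b})(x)\ge\sigma^2$ for all $a,b$. Hence $\mathbf j\in U(x)$.

Conversely, let $\mathbf j\in U(x)$. By (a), $D(\mathcal P_{a,j_a},\mathbb E^b_{j_b})(x)\ge\sigma^3$ for all $a,b$. By (b), $D(\mathcal P_{a,j_a},\mathbb E_{\mathbf j})(x)\ge\sigma^{4d}$ for all $a$. By (c), $D_{\mathbf j}(x)\ge\sigma^{4d^2+1}\ge\sigma^{5d^2}$. ∎

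## 4. Reduction to corners and proof of Theorem 3(a)

We use the following theorem of Lerner, Ombrosi and Pérez [LOP]. If $v$ is an $A_1$ weight and $1<r<\infty$, a Calderón–Zygmund operator has norm at most $C\,rr'[v]_{A_1}$ on $L^r(v)$. Here $C$ depends only on the Calderón–Zygmund constants.

**Proposition 8.** *Let $1<p<\infty$ and $f\in L^p(\mathbb R^d)$, and let $E,\xi$ be as above. There are a set $E'\subset E$ with $|E\setminus E'|\le n^{-d}|E|$, staircases $U(x)\subset Q$, and a function $\Phi$ with $\|\Phi\|_p\lesssim(\log n)^d\|f\|_p$, such that*
$$\Big|\sum_{\mathbf j\in Q}w(\mathbf j)\,T_{\mathbf j}^{\xi(x)}f(x)\Big|\le\big(\|w\|_\infty+\|\partial(w1_{U(x)})\|_{\ell^1}\big)\,\Phi(x)$$
*for every $x\in E'$ and every function $w$ supported in $Q$.*

*Proof.* Apply Lemma 7 with $\sigma=n^{-A}$. Choose $A=A(d,p)$ so large that $|E\setminus E'|\le n^{-d}|E|$ and $\sigma^{1/\max(p,p')}\le n^{-d}$.

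Put $Q_{\mathbf c}=\{\mathbf j\in Q:\mathbf j\ge\mathbf c\}$ and $u=w1_{U(x)}$. By (2),
$$\sum_{\mathbf j}u(\mathbf j)T^\xi_{\mathbf j}=\sum_{\mathbf c}\partial u(\mathbf c)\,T^\xi_{Q_{\mathbf c}}.$$
If $\partial u(\mathbf c)\ne0$, then $\mathbf c$ lies above a point of $U(x)$. So either $Q_{\mathbf c}$ is empty or $\mathbf c\in U(x)$. We may therefore take $\Phi=\Phi_1+\Phi_2$ on $E$, and $\Phi=0$ elsewhere, where
$$\Phi_1(x)=\sum_{\mathbf j\in Q:\ D_{\mathbf j}(x)<\sigma}|T^{\xi(x)}_{\mathbf j}f(x)|,\qquad \Phi_2(x)=\max_{\mathbf c\in Q:\ D_{\mathbf c}(x)\ge\sigma^{5d^2}}|T^{\xi(x)}_{Q_{\mathbf c}}f(x)|.$$

*Estimate of $\Phi_1$.* Fix $\mathbf j$ and consider the linear operator $f\mapsto1_{\{D_{\mathbf j}<\sigma\}}T_{\mathbf j}^{\xi(\cdot)}f$. It is dominated by convolution with a kernel of bounded integral, so its norms on $L^1$ and $L^\infty$ are $O(1)$.

For $L^2$, rescale so that $\mathbf j=0$. Let $R$ be a unit dyadic cube and $g=f1_{3R}$. For $x\in R$, $\nu\in\mathbb Z^d$ and $\xi\in\nu+[0,1)^d$, Fourier inversion and Cauchy–Schwarz give
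$$|T^\xi_{\mathbf j}f(x)|^2\lesssim\int|\hat g(\zeta)|^2(1+|\zeta-\nu|)^{-d-1}\,d\zeta .$$
Within $R\cap\{D_{\mathbf j}<\sigma\}$, each $\nu$ occurs on a set of measure less than $\sigma$. Summing over $\nu$ and $R$ shows that the $L^2$ norm is $O(\sigma^{1/2})$. By interpolation, the $L^p$ norm is $O(\sigma^{1/\max(p,p')})=O(n^{-d})$. Hence $\|\Phi_1\|_p\lesssim\|f\|_p$.

*Estimate of $\Phi_2$.* Let $R$ have scale $\mathbf c\in Q$. For the points $x\in R$ with $D_{\mathbf c}(x)\ge\sigma^{5d^2}$, the frequencies $\xi(x)$ lie in at most $\sigma^{-5d^2}$ rectangles with sides $2^{c_a}$. So there is a set $\Lambda_R$ of at most $n^C$ frequencies such that each such $\xi(x)$ satisfies $|\xi_a(x)-\eta_a|\le2^{c_a}n^{-d}$ for all $a$, for some $\eta\in\Lambda_R$.

The kernel of $T^\xi_{Q_{\mathbf c}}$ is supported where $|t_a|\le2^{-c_a}$. Replacing $\xi(x)$ by $\eta$ therefore causes an error of at most
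$$d\,n^{-d}\sum_{\mathbf j\in Q}|\psi_{j_1}\otimes\dots\otimes\psi_{j_d}|*|f|,$$
whose $L^p$ norm is $O(\|f\|_p)$. It remains to bound
$$H(x)=\max\big\{|T^\eta_{Q_{\mathbf c}}(f1_{3R})(x)|:\ \mathbf c\in Q,\ R\ni x\text{ of scale }\mathbf c,\ \eta\in\Lambda_R\big\}.$$

We use Rubio de Francia's extrapolation argument, and may assume $f\ne0$. Let $M_a$ be the Hardy–Littlewood maximal operator in $x_a$, and put
$$M=\sum_aM_a,\qquad W=\sum_{r\ge0}(2\|M\|_{p\to p})^{-r}M^r|f|.$$
Then $W>0$, $|f|\le W$, $\|W\|_p\le2\|f\|_p$ and $M_aW\lesssim W$.

Let $q=2p+\log n$ and $v=W^{(q-p)/(q-1)}$. Jensen's inequality gives $M_av\lesssim v$. Apply [LOP] on $L^{q'}(v)$ in each variable and take adjoints. This shows that every $T_B^\eta$ has norm at most $Cq^d$ on $L^q(v^{1-q})=L^q(W^{p-q})$. The rectangles $3R$ of a given scale have bounded overlap, so
$$\int H^qW^{p-q}\le n^C(Cq^d)^q\int|f|^qW^{p-q}\le n^C(Cq^d)^q\int W^p .$$
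By Hölder's inequality,
$$\int H^p\le\Big(\int H^qW^{p-q}\Big)^{p/q}\Big(\int W^p\Big)^{1-p/q}.$$
Hence $\|H\|_p\lesssim n^{C/q}q^d\|W\|_p\lesssim(\log n)^d\|f\|_p$. ∎

**Proof of Theorem 3(a).** Let $E\subset\{T_Q^*f>\lambda\}$ have finite measure. Choose $\xi$ with $|T_Q^{\xi(x)}f(x)|>\lambda$ on $E$. Proposition 8 with $w=1_Q$, together with Lemma 6, gives $\lambda\lesssim\kappa\Phi$ on $E'$. Since $|E'|\ge|E|/2$,
$$\lambda|E|^{1/p}\lesssim\kappa(\log n)^d\|f\|_p .$$
This holds for every $1<p<\infty$, so Marcinkiewicz interpolation gives the strong bound for $T_Q^*$. By locality the bound also holds for periodic functions.

Now use (1). By the same result in lower dimensions, the terms with $|A|<d$ have norm $O(n^{\lfloor(d-1)/2\rfloor}(\log n)^d)$. Since $n^{\lfloor(d-1)/2\rfloor}\le\kappa$, the proof is complete. ∎

## 5. Higher moments for bounded functions

Call a family of boxes *separated* if, on each coordinate axis, their projections are pairwise disjoint. The next lemma is a martingale relative of Finner's generalized Hölder inequality.

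**Lemma 9.** *Let $B_1,\dots,B_s$ be separated. Let $G_l$ be a union of dyadic rectangles of scale $B_l^+$ with $\mathbb E_{B_l^-}1_{G_l}\le\varepsilon$. If $R$ is a dyadic rectangle whose scale is at most $B_l^-$ for all $l$, then*
$$|R\cap G_1\cap\dots\cap G_s|\le\varepsilon^{s/d}|R|.$$

*Proof.* Let $\eta>0$ and $Y_{l,0}=1_{G_l}+\eta$. Obtain $Y_{l,a}$ from $Y_{l,a-1}$ by averaging in $x_a$ at scale $(B_l^-)_a$. Put $F_a=\prod_lY_{l,a-1}/Y_{l,a}$.

As a function of $x_a$, the $l$-th factor of $F_a$ is constant on intervals of scale $(B_l^+)_a$ and has mean one on intervals of scale $(B_l^-)_a$. These ranges of scales are disjoint. Integrating out the finest factor first, we see that $F_a$ has mean one on $R$.

By Hölder's inequality, $(F_1\cdots F_d)^{1/d}$ has mean at most one on $R$. On $\bigcap_lG_l$ it equals $\prod_l(Y_{l,0}/Y_{l,d})^{1/d}\ge(\varepsilon+\eta)^{-s/d}$. Let $\eta\to0$. ∎

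For $\|f\|_\infty\le1$, let $X_B(x)$ be the supremum of $T_B^*f$ over the dyadic rectangle of scale $B^+$ containing $x$.

**Lemma 10.** *For every $1\le p<\infty$ we have $\mathbb E_{B^-}X_B^p\lesssim(\#B)^{p/2}$.*

*Proof.* If $v=\max J$ and $|h|\le2^{-v}$, then
$$|\psi_J(t+h)-\psi_J(t)|\lesssim\sum_{j\in J}2^{2j-v}1_{|t|\le2^{1-j}},$$
and the right side has integral $O(1)$. So $X_B$ is bounded by the right side of (1), with $\|\rho_a\|_1\lesssim1$. By Minkowski's inequality it suffices to prove, in every dimension, that
$$N(B):=\sup_{\|f\|_\infty\le1}\big\|\mathbb E_{B^-}(T_B^*f)^p\big\|_\infty^{1/p}\le K(\#B)^{1/2}$$
for some $K=K(d,p)$. For $p=2$ this follows from Lemma 5 and locality. Thus the lemma holds for $p=2$.

For larger $p$ we argue in the spirit of the Hoffmann-Jørgensen inequality. We use induction on $d$, the case $d=0$ being trivial, and for fixed $d$ we use induction on $\#B$. We may assume $p\ge8d$. Fix an integer $s>pd/2$, and then an integer $L\ge s$ with
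$$(2s)^dL^{2d/p}(2/L)^{1/2}\le\tfrac12 .$$

If some side $J_a$ has fewer than $L$ elements, then $\|\psi_{J_a}\|_1\lesssim L$, and the claim follows from dimension $d-1$.

Otherwise, split each $J_a$ into $L$ nonempty intervals of at most $2\#J_a/L$ elements. This splits $B$ into $L^d$ cells $\Delta$. Put
$$Y=\max\ \min_{l\le s}X_{\Delta_l},$$
where the maximum is over separated families of $s$ cells. By the case $p=2$, Chebyshev's inequality and Lemma 9,
$$\mathbb E_{B^-}1_{\{Y>y\sqrt{\#B}\}}\le L^{ds}(Cy^{-2})^{s/d}.$$
Since $2s/d>p$, this gives $\mathbb E_{B^-}Y^p\lesssim(\#B)^{p/2}$.

Call a box *thin* if it is a union of cells and one of its sides is a single interval of the subdivision. There are at most $L^{2d}$ thin boxes $B'$, and each has $\#B'\le2\#B/L$.

Fix $x$. Among the cells with $X_\Delta(x)>Y(x)$, choose a maximal separated family. It has fewer than $s$ members, and every cell with $X_\Delta(x)>Y(x)$ shares a projection with one of them. Cut each axis at the ends of the projections of the chosen cells. This splits $B$ into at most $(2s)^d$ boxes. Each of them is thin or contains only cells with $X_\Delta(x)\le Y(x)$. Hence
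$$T_B^*f\le L^dY+(2s)^d\max_{B'\text{ thin}}T^*_{B'}f .$$
Bound the maximum by the $\ell^p$ norm and apply the induction hypothesis. This gives
$$N(B)\le\big(C+(2s)^dL^{2d/p}(2/L)^{1/2}K\big)(\#B)^{1/2}\le(C+K/2)(\#B)^{1/2},$$
with $C$ independent of $K$. A sufficiently large $K$ closes the induction. ∎

## 6. Proof of Theorem 3(b)

Let $d=2k$ and $\|f\|_\infty\le1$. By Lemma 5, the terms of (1) with $|A|<d$ have norm $O(n^{k-1/2})$ in $L^1(\mathbb T^d)$. By translation invariance it is therefore enough to prove, for $R_0=[0,1)^d$, that
$$\int_{R_0}\big(T_Q^*f-C\sqrt{\#Q}\big)_+\lesssim n^{k-1/4}. \tag{4}$$

Replace $f$ by $f1_{3R_0}$. Choose $\xi$ with $|T_Q^{\xi(x)}f(x)|\ge T_Q^*f(x)-1$, and apply Proposition 8 with $E=R_0$ and $p=2$. Since $T_Q^*f\lesssim n^d$, the set $R_0\setminus E'$ contributes $O(1)$ to (4).

Put $L=\lceil\sqrt n\rceil$ and $\mu_a=\lceil n_a/L\rceil\le L$. Split $\{1,\dots,n_a\}$ into at most $L$ intervals of at most $\mu_a$ elements. This divides $Q$ into *cells*.

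### Step 1. A bound along all chains

A *grid box* is a box that is a union of cells. Its *shape* $(r_1,\dots,r_d)$ counts its cells in each direction. For such a box put
$$Z_B=X_B\prod_a(r_a\mu_a)^{-1/2}.$$
By Lemma 10, $\mathbb E_{B^-}Z_B^{24d^2}\lesssim1$.

A *chain* is a separated sequence of grid boxes of a common shape whose projections move monotonically along each axis. The direction may depend on the axis. There are at most $(2L)^d\binom Ls^d\le(2L)^d(eL/s)^{ds}$ chains of length $s$. Define
$$Z=\max_{1\le s\le L}\ \max_{\text{chains }B_1,\dots,B_s}(s/L)^{1/8}\min_lZ_{B_l}.$$
Chebyshev's inequality and Lemma 9 give
$$|R_0\cap\{Z>y\}|\le\sum_{s=1}^L(2L)^d\Big(\frac{eL}s\Big)^{ds}\Big(\frac Cy\Big)^{24ds}\Big(\frac sL\Big)^{3ds}\le L^{-d}\sum_{s\ge1}\Big(\frac{C'}y\Big)^{24ds}.$$
In the last step we used $(s/L)^s\le2^s/L$. Hence, for a constant $y_0$,
$$\int_{R_0}(Z-y_0)_+\lesssim L^{-d}\le n^{-k}. \tag{5}$$

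A subsequence of a chain is a chain. So the $l$-th largest value of $Z_B$ along a chain is at most $Z(L/l)^{1/8}$. Consequently, for every chain of length at most $s$,
$$\sum_lZ_{B_l}\lesssim Z\,s\,(L/s)^{1/8}. \tag{6}$$

### Step 2. Locating the corners

Fix $x\in E'$ and write $U=U(x)$. For $a<b$ let
$$\Gamma_{ab}=\{(j,l)\in U_{ab}:\ (j-1,l-1)\notin U_{ab}\}.$$
No point of $\Gamma_{ab}$ exceeds another in both coordinates. Therefore the two-dimensional cells meeting $\Gamma_{ab}$ lie on a lattice path $\gamma_{ab}$ of at most $2L$ cells, whose steps go right or down.

For a matching $\pi$, let $\Sigma_\pi\subset Q$ be the product of the paths $\gamma_{ab}$ with $\{a,b\}\in\pi$. It is a union of at most $(2L)^k$ cells. By (3), it contains every corner of type $\pi$ that lies in $Q$. Put $w=1_Q-\sum_\pi1_{\Sigma_\pi}$. We claim that
$$\|\partial(w1_U)\|_{\ell^1}\lesssim n^{k-1/2}. \tag{7}$$

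For a cell $\Delta$ let $e_\Delta=\partial1_{U\cap\Delta}-1_\Delta\,\partial1_U$. Then
$$\partial(w1_U)=\Big(1-\sum_\pi1_{\Sigma_\pi}\Big)\partial1_U-\sum_\pi\sum_{\Delta\subset\Sigma_\pi}e_\Delta .$$

The function $e_\Delta$ is supported at points with $\Delta^-_a\le c_a\le\Delta^+_a+1$ for all $a$, where at least one of these inequalities is an equality. Statement 1 of Lemma 6, applied to $U$ and to $U\cap\Delta$, gives $\|e_\Delta\|_{\ell^1}\lesssim L^{k-1}$. So the double sum has norm $O(L^{2k-1})=O(n^{k-1/2})$.

The first term is bounded. It can be nonzero only at corners of three kinds: those outside $Q$, those having no type, and those of some type $\pi$ that lie in $\Sigma_{\pi'}$ with $\pi'\ne\pi$. By Lemma 6 there are $O(n^{k-1})$ corners of the first two kinds.

For the third kind, choose $\{a,b\}\in\pi'\setminus\pi$. There are at most $2L^3$ choices for $(c_a,c_b)$. The indices $a$ and $b$ belong to different pairs of $\pi$, so by (3) each choice extends to $O(n^{k-2})$ corners of type $\pi$. The total is $O(n^{k-1/2})$, and (7) follows.

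### Step 3. The sum over $\Sigma_\pi$

Split each path into *runs* as follows. A row of the path with at least two cells is a horizontal run. In each column, the remaining cells of the path form an interval, which is a vertical run if it is nonempty.

Divide the runs into three classes: vertical, odd-numbered horizontal, and even-numbered horizontal. Each class is separated and monotone in the plane. Divide each class further into *families* according to the number $r$ of cells in a run.

If a family has $s$ members, then $s\le L$. Also $\sum rs\le2L$, the sum being over all families of one path. Young's inequality gives $r^{1/2}(s/L)^{7/8}\le rs/L+r^{-3}$, and each $r$ occurs in at most three families. Hence
$$\sum_{\text{families}}r^{1/2}(s/L)^{7/8}\lesssim1. \tag{8}$$

Choose one family for each of the $k$ pairs of $\pi$, with parameters $(r_l,s_l)$, and let $s_0=\min_ls_l$. The products of their runs are grid boxes of a common shape, indexed by $\prod_l\{1,\dots,s_l\}$. Partition this index set into lines parallel to $(1,\dots,1)$. There are at most $k\,s_1\cdots s_k/s_0$ such lines, and each gives a chain of length at most $s_0$. By (6), the sum of $X_B$ over these boxes is
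$$\lesssim Z\,(L/s_0)^{1/8}\prod_a\mu_a^{1/2}\prod_lr_l^{1/2}s_l\ \le\ Z\prod_a(L\mu_a)^{1/2}\prod_lr_l^{1/2}(s_l/L)^{7/8}.$$

As the families vary, these boxes partition $\Sigma_\pi$. Using (8) and $L\mu_a\le n_a+L$, we obtain
$$\Big|\sum_{\mathbf j\in\Sigma_\pi}T_{\mathbf j}^{\xi(x)}f(x)\Big|\lesssim Z(x)\prod_a(n_a+L)^{1/2}\lesssim Z(x)\big(\sqrt{\#Q}+n^{k-1/4}\big). \tag{9}$$

### Conclusion

We have $1_Q=w+\sum_\pi1_{\Sigma_\pi}$ and $\|w\|_\infty\lesssim1$. Proposition 8, (7) and (9) therefore give, on $E'$,
$$T_Q^*f\lesssim\sqrt{\#Q}+n^{k-1/4}+n^k(Z-y_0)_++n^{k-1/2}\Phi .$$
Now (5) and $\|\Phi\|_2\lesssim(\log n)^d$ imply (4). ∎

## 7. Proof of convergence in Theorems 1 and 2

Let $N_t=2^{2^t}$. Let $V_t$ be the product de la Vallée Poussin mean whose multiplier equals one on $[-N_t/2,N_t/2]^d$ and vanishes outside $[-N_t,N_t]^d$. For $t\ge1$ put $g_t=V_tf-V_{t-1}f$. The spectrum of $g_t$ lies in $N_{t-1}/2<|\nu|_\infty\le N_t$, and Jackson's inequality gives
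$$\|g_t\|_p\lesssim\omega(f,1/N_{t-1})_p\qquad(1<p\le\infty).$$
Under each of our hypotheses $\|g_t\|_1\le C_f\,2^{-kt}$. Hence $V_tf\to f$ almost everywhere.

Given $\mathbf m$, let $s$ and $s'$ be the least integers with $\min_am_a\le N_s$ and $\max_am_a\le N_{s'}$. Then $s\to\infty$ in the Pringsheim limit, and for $s\ge1$,
$$S_{\mathbf m}f-V_{s-1}f=\sum_{t=s}^{s'+1}S_{\mathbf m}g_t. \tag{10}$$
We must show that (10) tends to zero almost everywhere.

For $s\le t$ put
$$G_{s,t}=\sup\{|S_{\mathbf m}g_t|:\ \min_am_a\le N_s\}.$$
Indices larger than $N_t$ may be replaced by $N_t$. So $G_{s,t}$ is the maximum of $d$ functions $S^*_{\mathbf n}g_t$, where $\mathbf n$ has one entry $2^s$ and all other entries $2^t$.

**Theorem 1.** By hypothesis, $\varepsilon_t=2^{kt}\|g_t\|_\infty\to0$. Theorem 3(b) gives
$$G_{s,t}\le C\varepsilon_t2^{(s-t)/2}+e_{s,t},\qquad e_{s,t}\ge0,\qquad\|e_{s,t}\|_1\lesssim\varepsilon_t2^{-t/4}.$$
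Thus $\sum_t\sum_{s\le t}e_{s,t}$ is integrable, and so finite almost everywhere. The modulus of (10) is at most
$$C\sup_{t\ge s}\varepsilon_t+\sum_{t\ge s}e_{s,t},$$
which tends to zero almost everywhere as $s\to\infty$. ∎

**Theorem 2.** Put $b_t=2^{kt}t^d\|g_t\|_p$. The first hypothesis implies $\sum b_t^p<\infty$, as one sees by grouping the terms with $N_{t-2}<j\le N_{t-1}$. The second implies the same with $p=2$, by Parseval's identity.

Define $G'_{s,t}$ like $G_{s,t}$, with the extra restriction $\max_am_a>N_t$. Theorem 3(a) gives
$$\|G_{t,t}\|_p\lesssim b_t,\qquad\|G'_{s,t}\|_p\lesssim2^{s-t}b_t .$$
For even $d$ the second bound is immediate. For odd $d$, the partial sum in a variable with $m_a>N_t$ acts on $g_t$ as the identity. We freeze that variable and apply Theorem 3(a) in dimension $2k$.

For $t<s'$ we have $\max_am_a>N_t$. So the modulus of (10) is at most
$$\sum_{t\ge s}G'_{s,t}+2\sup_{t\ge s}G_{t,t}.$$
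We have $\sum_t\|G_{t,t}\|_p^p<\infty$, and Young's convolution inequality gives
$$\sum_s\Big\|\sum_{t\ge s}G'_{s,t}\Big\|_p^p\lesssim\sum_tb_t^p<\infty .$$
Hence both terms tend to zero almost everywhere as $s\to\infty$. ∎

## 8. Proof of Theorem 4, and sharpness

We use Fefferman's estimate [F1]. Let $f_\lambda(x,y)=e^{i\lambda xy}$ on $[0,2\pi)^2$. There are a square $\Omega$ and $c>0$ such that, for all large $\lambda$,
$$\max_{m_1,m_2\le7\lambda}|S_{\mathbf m}f_\lambda|\ge c\log\lambda\quad\text{on }\Omega .$$
Tensor products of these functions show that the power $n^k$ in Theorem 3(a) is necessary when all $n_a=n$.

Put $F_t=V_tf_{N_t/14}$. These polynomials are uniformly bounded and have degree at most $N_t$ in each variable. For large $t$ they satisfy $\sup_{\mathbf m}|S_{\mathbf m}F_t|\gtrsim2^t$ on $\Omega$.

Fejér's polynomials $h_t(y)=\sum_{j\le t}j^{-1}\sin jy$ are also uniformly bounded. The positive-frequency part of $h_t$ has modulus $\gtrsim\log t$ for $|y|\le1/t$. Put $y_t=\sum_{j\le t}1/j$. The arcs $[y_t-1/t,y_t]$ cover every point of $\mathbb T$ infinitely often.

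For $d=2k+1$ and a large $t_0$, define
$$f(x)=\sum_{t\ge t_0}\frac{2^{-kt}}{\log t}\;e^{2iN_t(x_1+\dots+x_d)}\,h_t(x_d-y_t)\prod_{l=1}^kF_t(x_{2l-1},x_{2l}).$$
The spectrum of the $t$-th term lies in $[N_t,3N_t]^d$, and these cubes are disjoint. Bernstein's inequality gives
$$\omega(f,\delta)_\infty\lesssim\sum_t\frac{2^{-kt}}{\log t}\min(1,N_t\delta)\lesssim\ell_1^{-k}\ell_3^{-1}.$$
For the last step, split the sum at the first $t$ with $N_t\ge\delta^{-1/2}$.

Let $x\in\Omega^k\times\mathbb T$. For infinitely many $t$ there is a box of frequencies inside $[N_t,3N_t]^d$ over which the Fourier series of $f$ at $x$ has sum of modulus $\gtrsim1$. All frequencies of $f$ are positive. So this sum is a signed sum of $2^d$ values $S_{\mathbf m}f(x)$ with $\min_am_a\ge N_t-1$, and the signs add up to zero. Therefore $S_{\mathbf m}f(x)$ does not converge. This proves Theorem 4.

For $d=2k$, omit the factors $h_t$ and $1/\log t$. The same argument recovers divergence on a set of positive measure with $\omega(f,\delta)_\infty=O(\ell_1^{-k})$, as in [BN] and [B].

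In both parities, the example satisfies $\omega(f,\delta)_p=O(\ell_1^{-k})$ for every $p$. It also satisfies $\sum|\hat f(\nu)|^2(\log|\nu|)^\beta<\infty$ for every $\beta<2k$. This proves the sharpness assertions of Theorem 2. ∎
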